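# The optimal time of stability for the non-resonant nonlinear quantum harmonic oscillator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the nonlinear quantum harmonic oscillator on $\mathbb R$, made non-resonant by a random Hermite multiplier. Birkhoff normal forms show that solutions of size $\varepsilon$ in the adapted Sobolev space $\widehat H^s$ stay small for times $\varepsilon^{-r}$, provided that $s$ is large with respect to $r$. We prove that this smoothness assumption cannot be removed. For quintic and higher nonlinearities, almost every multiplier with fast enough power decay, and every large $s$, there are solutions whose norm goes from $\varepsilon$ to $1/\varepsilon$ within time $\varepsilon^{-Cs}$. We also prove that no solution reaches size $2\varepsilon$ before time $\varepsilon^{-cs}$.

## 1. Introduction

The basic theorem on small solutions of non-resonant Hamiltonian PDEs says that a solution of size $\varepsilon$ in $H^s$ keeps this size for times $\varepsilon^{-r}$, as soon as $s\ge s_0(r)$ [3, 14]. The condition on $s$ comes from the small divisors, and it has been suspected to be an artefact of the proof. This suspicion, supported by numerical experiments, motivates the low regularity normal forms of Bernier and Grébert [4] and, for the harmonic oscillator, of Abou Khalil [1]. These works remove the condition on $s$, but they control only the low modes.

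In this article we show that, for the harmonic oscillator, the condition is necessary to control the high modes. We also determine the order of magnitude of $s_0(r)$: it is linear in $r$.

### 1.1 The model

Let $T=-\partial_x^2+x^2$ and let $(h_j)_{j\ge0}$ be the Hermite basis, so that $Th_j=\lambda_jh_j$ with $\lambda_j=2j+1$. We study the equation of Grébert, Imekraz and Paturel [14],
$$i\partial_tu=(T+M)u+\varsigma|u|^{2p}u,\qquad x\in\mathbb R.\tag{NLS}$$
Here $p\ge1$ is an integer, $\varsigma=\pm1$, and
$$Mh_j=m_jh_j,\qquad m_j=\tilde m_j(1+j)^{-k},$$
where $k\ge1$ and the $\tilde m_j$ are independent and uniform in $[-\frac12,\frac12]$.

The space $\widehat H^s=\{u\in H^s:\langle x\rangle^su\in L^2\}$ is normed by $\|u\|_s^2=\sum\lambda_j^s|u_j|^2$, where $u=\sum u_jh_j$. For $s\ge1$ we have
$$\|fg\|_s\lesssim\|f\|_s\|g\|_1+\|f\|_1\|g\|_s.\tag{1.1}$$
By (1.1) and the conservation of mass and energy, data in $\widehat H^s$ which are small in $\widehat H^1$ generate global solutions in $\widehat H^s$, and $\|u(t)\|_1\lesssim\|u(0)\|_1$.

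### 1.2 Main results and comments

**Theorem 1.1 (Instability).** *There is an absolute constant $C_*$ with the following property. Let $p\ge2$ and $k\ge15$. There exists $s_*=s_*(p,k)$ such that, for almost every $M$, every $s\ge s_*$ and every small enough $\varepsilon>0$, equation (NLS) has a solution satisfying*
$$\|u(0)\|_s\le\varepsilon\qquad\text{and}\qquad\|u(t)\|_s>\varepsilon^{-1}\quad\text{for some }\ 0<t\le\varepsilon^{-C_*ps/k}.$$

**Theorem 1.2 (Stability).** *Let $p\ge1$ and $k\ge1$. For almost every $M$, every integer $r\ge1$, every $s\ge200kr$ and every small enough $\varepsilon$, all solutions with $\|u(0)\|_s\le\varepsilon$ satisfy*
$$|t|\le\varepsilon^{-2pr}\implies\|u(t)\|_s\le2\varepsilon\quad\text{and}\quad\sum_j\lambda_j^s\big||u_j(t)|^2-|u_j(0)|^2\big|\lesssim\varepsilon^{2p+2}.$$

Taking $s_*\ge200k$ and $r=\lfloor s/200k\rfloor$, we obtain the time of stability up to absolute constants in the exponent.

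**Corollary 1.3.** *Under the assumptions of Theorem 1.1, let $2\varepsilon\le\varrho\le1/\varepsilon$. Let $t_s(\varepsilon,\varrho)$ be the infimum of the times $t>0$ at which some solution with $\|u(0)\|_s\le\varepsilon$ has $\|u(t)\|_s>\varrho$. Then*
$$\varepsilon^{-ps/(200k)}\le t_s(\varepsilon,\varrho)\le\varepsilon^{-C_*ps/k}.$$

**Comments regarding the main results.**

- The theorem of [14] gives stability for times $\varepsilon^{-r}$ for all $s\ge s_0(r)$. By Corollary 1.3, the best $s_0(r)$ is comparable to $kr/p$ for large $r$.
- The origin is Lyapunov unstable in $\widehat H^s$, although the Birkhoff normal form is integrable at every order. The equation is not tuned: the nonlinearity is the usual one, the multiplier is typical, and the instability occurs for all small $\varepsilon$.
- There is no conflict with [1, 4]. The growth is carried by a tiny mass at very high frequency, and the low actions hardly move.
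- Theorem 1.1 concerns finite times. It does not cover $p=1$, small $k$, the range $1<s<s_*$, or the multiplicative potentials of [1]. The assumption $p\ge2$ enters through Lemmas 2.2 and 5.1.

**Literature and related results.** For NLS on the circle, a stability exponent linear in $s$ was obtained by Biasco, Massetti and Procesi [6], using the Diophantine condition of Bourgain [8]. Theorem 1.2 is the analogue for (NLS). For special multipliers, constant on dyadic blocks, the condition $s\ge s_0(r)$ can be removed on tori [5].

In the other direction, norm growth for the resonant cubic NLS on $\mathbb T^2$ goes back to [10], and Chen [9] recently constructed unbounded orbits. Guardia [15] and Giuliani [13] allow a convolution potential. For small data they require it to be smooth enough in terms of $s$, so that it only perturbs the resonant dynamics. Our regime is the opposite one: $M$ is fixed and $s$ is arbitrarily large.

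In dimension one, Bourgain [7] obtained growth for a wave equation with a specially chosen spectrum. Yu and Li [21] proved that Gevrey stability times are sharp for specially built nonlocal Hamiltonians. For linear oscillators with a prescribed time-dependent perturbation, see [11, 12, 16, 18]. We know of no earlier matching bounds for a local nonlinearity and almost every value of the external parameter.

### 1.3 Sketch of the proofs

The unstable solution has four components of very different sizes.

1. The modes $0,1,2$ have frozen actions. As in [17], these actions serve as parameters which move the other frequencies.
2. Two modes $n,n+2$ are tuned so that their frequencies differ by almost exactly $4$. They make $\int|u|^{2p}dx$ oscillate at this frequency.
3. Four modes $l,l+2,l',l'+2$ are tuned to a resonance along which the nonlinear detuning vanishes. Their actions then drift slowly, as in the non-steep examples of [20]. This drift slowly changes the frequency in item 2.
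4. A wave packet of very high energy crosses the origin about once per time $\pi/2$, and its phase locks to the oscillation of $\int|u|^{2p}dx$. As the frequency of this oscillation approaches $4$, the energy of the packet increases so as to keep the lock. This is the phase stability principle of the synchrotron [19], also called autoresonance.

Items 2 and 3 impose three equations on the three parameters. A Borel–Cantelli argument provides modes for which these equations can be solved while the other relevant divisors stay large.

Both theorems start from a normal form without small divisors, in the spirit of [1, 4]. We solve its cohomological equations by averaging along periodic flows, as in [2], so that it holds in every $\widehat H^\sigma$ with $\sigma\ge1$.

**Organization of the article.** Section 2 contains the arithmetic and the choice of the modes. Sections 3 and 4 construct the normal forms and prove Theorem 1.2. Theorem 1.1 is proved in Section 5. The Appendix lists the facts on Weyl quantization that we use.

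### 1.4 Notations

- For a finitely supported $\kappa\in\mathbb Z^{\mathbb N}$ we set $|\kappa|=\sum|\kappa_j|$, and we call $\mathfrak m(\kappa)=\sum j\kappa_j$ its *momentum*. The canonical basis is $(e_j)$.
- For a list of indices $\mathbf j$, $\mathfrak p(\mathbf j)$ is the product of the $\lambda_{j_i}$ with the two largest factors omitted.
- $\Pi_{\ge a}$ and $\Pi_{<a}$ are the spectral projectors of $T$.
- The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on $M,p,k,s$ and on the orders of the normal forms. They never depend on $\varepsilon$ or on the large parameter $L$ below.

## 2. Non-resonance and resonance conditions

### 2.1 Preliminaries on spectral analysis

**Lemma 2.1.** *There are polynomials $P_0=1/\pi$, $P_1=x^2/(2\pi)+\mathrm{const}$, $P_2,\dots$ such that, for every $N$ and uniformly in $j$ and $x$,*
$$h_j=(2/\pi)^{1/2}\lambda_j^{-1/4}\Big(\cos(\sqrt{\lambda_j}\,x-j\pi/2)+O(\lambda_j^{-1/2}\langle x\rangle^C)\Big),\tag{2.1}$$
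$$h_j^2=\sum_{i<N}\lambda_j^{-1/2-i}P_i+\operatorname{Re}\big(e^{2i\sqrt{\lambda_j}x}Q_j\big)+O(\lambda_j^{-N}\langle x\rangle^{C_N}).\tag{2.2}$$
*Here the $Q_j$ are polynomials whose degree and coefficients are bounded in terms of $N$.*

*Proof.* With $\varkappa=\sqrt{\lambda_j}$ we have
$$h_j(x)=h_j(0)\cos\varkappa x+h_j'(0)\frac{\sin\varkappa x}{\varkappa}+\frac1\varkappa\int_0^x\sin(\varkappa(x-y))\,y^2h_j(y)\,dy.$$
We iterate this formula, bound the last term using $|h_j|\le1$, and expand the explicit values $h_j(0)$, $h_j'(0)$ by Stirling's formula. This gives (2.1). After squaring, it also gives (2.2) with a non-oscillating part $\sum\varkappa^{-1-i}\tilde P_i$, where the polynomials $\tilde P_i$ might depend on the parity of $j$.

The function $y=h_j^2$ solves $y'''=4(x^2-\lambda_j)y'+4xy$. Testing this against Schwartz functions gives
$$\tilde P_{i+2}'=x^2\tilde P_i'+x\tilde P_i-\tfrac14\tilde P_i''',\qquad\tilde P_{-2}=\tilde P_{-1}=0.$$
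The constants of integration are fixed by the identity $\int e^{-x^2}h_j^2=2^{-1/2}4^{-j}\binom{2j}{j}$, which follows from Mehler's formula. The expansion of its right side does not depend on the parity and contains only the powers $\lambda_j^{-1/2-i}$. The claim follows. ∎

For $\iota\in[0,\infty)^3$ and $q\ge1$, set
$$W_q(\iota;x)=\int_{\mathbb T^3}\Big|\sum_{j=0}^2\sqrt{\iota_j}\,e^{i\vartheta_j}h_j(x)\Big|^{2q}\frac{d\vartheta}{(2\pi)^3}.$$
This is a homogeneous polynomial of degree $q$ in $\iota$ with Schwartz coefficients. For $p\ge2$ and $\zeta>0$, let
$$c_i(\iota)=(p+1)\int W_pP_i,\qquad\Gamma(\iota)=\frac{\int W_{p-1}\cos(\zeta x)}{\int W_{p-1}}-\frac12.$$

**Lemma 2.2.** *There are $\zeta>0$ and a ray in $(0,\infty)^3$ at each point of which $\Gamma=0$ and $(c_0,c_1,\Gamma)$ is a local diffeomorphism.*

*Proof.* The function $c_0>0$ is homogeneous of degree $p$, while $c_1/c_0$ and $\Gamma$ have degree $0$. So it suffices to study $(c_1/c_0,\Gamma)$ as a function of $(\iota_1,\iota_2)$, with $\iota_0=1$. We have
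$$W_q=h_0^{2q}\Big(1+q^2\big(2x^2\iota_1+\tfrac12(2x^2-1)^2\iota_2\big)\Big)+O(\iota_1^2+\iota_2^2).$$
The weight $h_0^{2q}$ is a Gaussian of variance $v_q=1/(2q)$. Hence $\Gamma(1,0,0)=0$ when $v_{p-1}\zeta^2=2\log2$, and $\partial_\zeta\Gamma\ne0$ there.

Modulo constants, the two polynomials above span $x^2$ and $x^4$. In this basis, the rows of the Jacobian matrix are proportional to the covariances of $(x^2,x^4)$ with $x^2$ (for the variance $v_p$) and with $\cos\zeta x$ (for the variance $v_{p-1}$). These are nonzero multiples of
$$(1,\,6v_p)=\Big(1,\frac3p\Big)\qquad\text{and}\qquad\big(1,\,v_{p-1}(6-v_{p-1}\zeta^2)\big)=\Big(1,\frac{3-\log2}{p-1}\Big).$$
They are independent because $\log2$ is irrational. It remains to take $\iota_1,\iota_2>0$ small and to adjust $\zeta$. ∎

We fix this $\zeta$ from now on.

### 2.2 Non-resonance conditions

**Lemma 2.3.** *Let $k\ge1$. Almost surely, for every $d$, the following hold for all $|\kappa|\le d$.*

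*(i) If $a\in\mathbb Z$ and $(a,\kappa_0,\kappa_1,\kappa_2)\ne0$, then $|2a+\kappa\cdot m|\gtrsim_d1$.*

*(ii) If $\kappa$ has support $j_1>\dots>j_q$ with $q\ge3$, then $|\kappa\cdot m|\gtrsim_d(\lambda_{j_3}\cdots\lambda_{j_q})^{-48k}$.*

*Proof.* (i) Almost surely $1,m_0,m_1,\dots$ are rationally independent. If (i) fails along a sequence, we may assume that $a$ is constant and that $\kappa$ converges coordinatewise. Since $m_j\to0$, the limit is a nontrivial rational relation, a contradiction.

(ii) For $\kappa\neq0$, the event $|\kappa\cdot m|\le\gamma\prod_{\operatorname{supp}\kappa}\lambda_j^{-k-2}$ has probability at most $2\gamma\prod_{\operatorname{supp}\kappa}\lambda_j^{-2}$. This is summable over $|\kappa|\le d$. Hence, almost surely,
$$|\kappa\cdot m|\gtrsim_d\prod_{j\in\operatorname{supp}\kappa}\lambda_j^{-k-2}\qquad(0<|\kappa|\le d).\tag{2.3}$$
Let $D_i=\lambda_{j_i}\cdots\lambda_{j_q}$. Suppose that $\lambda_{j_2}\ge CD_3^3$ with $C$ large. Then the terms $j_1,j_2$ of $\kappa\cdot m$ are negligible compared with the bound (2.3) for the sum of the other terms, and $|\kappa\cdot m|\gtrsim D_3^{-k-2}$.

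Otherwise $D_2\lesssim D_3^4$, and we repeat the argument with $j_1$. Either $|\kappa\cdot m|\gtrsim D_2^{-k-2}$, or $D_1\lesssim D_2^4$ and (2.3) applies. In all cases $|\kappa\cdot m|\gtrsim D_3^{-16(k+2)}$. ∎

### 2.3 Choice of the resonant modes

Let $p\ge2$ and $k\ge15$. For a large integer $L$, define $\rho$ and $K$ by
$$\rho^p=L^{2-k}=K^{3/2-k},\qquad\text{so that}\qquad K=L^{1-1/(2k-3)}.$$
Consider an integer $n\in[K,2K]$ and an even integer $l\in[L,2L]$. Let $l'$ be the odd integer for which $2(\sqrt{\lambda_{l'}}-\sqrt{\lambda_l})$ is closest to $\zeta$. This quantity is then $\zeta+O(L^{-1/2})$. Set
$$S=\{n,n+2,l,l+2,l',l'+2\},\qquad\mathbf a=e_{n+2}-e_n,\qquad\mathbf b=e_{l+2}-e_l-e_{l'+2}+e_{l'}.$$
With $\mathsf c=p^2(p+1)/4$, define the following polynomials in $\iota$:
$$\mathsf f_j=(p+1)\int W_ph_j^2,\qquad\Omega^0_j=m_j+\varsigma\rho^p\,\mathsf f_j,$$
$$A_{ij}=(2-\delta_{ij})\,\mathsf c\int W_{p-1}h_i^2h_j^2,\qquad J=8\mathsf c\int W_{p-1}h_lh_{l+2}h_{l'}h_{l'+2}.$$

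**Proposition 2.4.** *Fix $d\ge4$. Almost surely, for all large $L$, there are $n$, $l$ and a closed ball $\mathcal B$ of radius $L^{6-k}$, contained in a fixed compact subset of $(0,\infty)^3$, with the following properties.*

*(i) On $\mathcal B$, $J\asymp L^{-1}$ and $\mathbf a\cdot A\mathbf b\asymp K^{-3/2}L^{-2}$, and both are positive.*

*(ii) Let $|\kappa|\le d$, $\operatorname{supp}\kappa\subset[3,3dL]$, $\sum_{j\notin S}|\kappa_j|\le2$ and $\kappa\notin\operatorname{span}(\mathbf a,\mathbf b)$. Then $|\kappa\cdot\Omega^0|\ge L^{-k-6}$ on $\mathcal B$.*

*(iii) Let $E_1,E_2,E_3$ be continuous on $\mathcal B$, with $|E_1|+|E_2|\le L^{1/2}\rho^{2p}$ and $|E_3|\le L^2\rho^p$. Then there is a point of $\mathcal B$ at which*
$$\mathbf a\cdot\Omega^0=E_1,\qquad\mathbf b\cdot\Omega^0=E_2,\qquad J+\mathbf b\cdot A\mathbf b=E_3.$$

*Proof.* **Step 1: asymptotics.** Let
$$\alpha=\sum\mathbf a_j\lambda_j^{-1/2}\sim-2\lambda_n^{-3/2},\qquad\beta=\sum\mathbf b_j\lambda_j^{-1/2}\sim-3\zeta\lambda_l^{-2}.$$
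We insert (2.2) in the three quantities below. All the oscillating terms have frequency $\gtrsim\sqrt K$, so they contribute $O(L^{-\infty})$. This gives
$$\frac{\mathbf a\cdot\mathsf f}{\alpha}=c_0+\frac{3c_1}{\lambda_n}+O(K^{-2}),\qquad\frac{\mathbf b\cdot\mathsf f}{\beta}=c_0+O(L^{-1}),\qquad\mathbf a\cdot A\mathbf b\sim\frac{2\mathsf c\,\alpha\beta}{\pi^2}\int W_{p-1}.$$

Next we use (2.1). The mean of $\cos^4$ is $3/8$. The slowly varying part of $\cos^2(\sqrt{\lambda_l}x)\sin^2(\sqrt{\lambda_{l'}}x)$ tends to $\frac14-\frac18\cos\zeta x$. Moreover $\sum\mathbf b_jh_j^2=O(L^{-1}\langle x\rangle^C)$. With $\mathsf s=4\mathsf c\pi^{-2}\lambda_l^{-1}\int W_{p-1}$, we obtain
$$J=\mathsf s\big(\tfrac32-\Gamma+o(1)\big),\qquad\mathbf b\cdot A\mathbf b=\mathsf s\big(-\tfrac32+o(1)\big).$$
This proves (i) on every compact subset of $(0,\infty)^3$.

These expansions hold coefficientwise in $\iota$, and $K/L\to0$. Therefore the map
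$$\Psi=\Big(\frac{\mathbf a\cdot\mathsf f}\alpha,\ \frac{\lambda_n}3\Big(\frac{\mathbf a\cdot\mathsf f}\alpha-\frac{\mathbf b\cdot\mathsf f}\beta\Big),\ -\frac{J+\mathbf b\cdot A\mathbf b}{\mathsf s}\Big)$$
converges to $(c_0,c_1,\Gamma)$ in $C^1_{\rm loc}$, uniformly in $n$ and $l$.

**Step 2: selection.** Let
$$Y_1=-\frac{\varsigma\,\mathbf a\cdot m}{\rho^p\alpha},\qquad Y_2=-\frac{\varsigma\,\mathbf b\cdot m}{\rho^p\beta}.$$
When $E_1=E_2=E_3=0$, the system in (iii) reads
$$\Psi(\iota)=\big(Y_1,\tfrac13\lambda_n(Y_1-Y_2),0\big).\tag{2.4}$$
By the choice of $\rho$ and $K$, each $Y_i$ is a combination of the $\tilde m_j$ with coefficients of size $\asymp1$. Its density is thus bounded below on a fixed interval around $0$.

Fix a point $\iota^*$ on the ray of Lemma 2.2 with $c_0(\iota^*)$ in the interior of this interval. For large $L$, the map $\Psi$ has a uniformly Lipschitz local inverse on a ball of fixed radius $4\delta$ around $(c_0(\iota^*),c_1(\iota^*),0)$. We may take $\delta$ small. Then (2.4) has a solution $\iota^0$ if
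$$|Y_1-c_0(\iota^*)|\le\delta,\qquad\big|\tfrac13\lambda_n(Y_1-Y_2)-c_1(\iota^*)\big|\le\delta.\tag{2.5}$$

For $n\in4\mathbb N$ and $l\in8\mathbb N$, the vectors $\mathbf a$ and $\mathbf b$ have pairwise disjoint supports. So the probability that no $n$ satisfies the first condition is at most $e^{-cK}$. Given the first such $n$ and the value of $Y_1$, each $l$ satisfies the second condition with probability $\gtrsim1/K$, independently. The probability that none does is at most $e^{-cL/K}$. Both bounds are summable in $L$.

**Step 3: the other divisors.** Fix $n$, $l$ and $\kappa$ as in (ii). The orthogonal complement of $\{\mathbf a,\mathbf b\}$ is spanned by the $e_j$ with $j\notin S$, together with vectors $e_i\pm e_j$ whose indices lie both in $\operatorname{supp}\mathbf a$ or both in $\operatorname{supp}\mathbf b$. One of these vectors, say $e$, satisfies $|\kappa\cdot e|\ge1$.

Moving $m$ in the direction $e$ changes neither (2.5) nor $\iota^0$. The coordinates involved range over intervals of comparable lengths $\gtrsim L^{-k}$. By Fubini's theorem, the probability that (2.5) holds and $|\kappa\cdot\Omega^0(\iota^0)|\le2L^{-k-6}$ is $O(L^{-6})$. There are $O(L^4)$ triples $(n,l,\kappa)$. By the Borel–Cantelli lemma, almost surely none of these events occurs for large $L$, and (2.5) holds for some $n,l$.

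Let $\mathcal B$ be centered at $\iota^0$. On $\mathcal B$ the divisors vary by $O(L^{8-2k})$, which is $o(L^{-k-6})$ since $k\ge15$. This proves (ii).

**Step 4.** The functions $E_i$ change the right side of (2.4) by $O(L^{7/2}\rho^p)=o(L^{6-k})$. Applying $\Psi^{-1}$ turns the system into a fixed point problem for a continuous map from $\mathcal B$ to itself. Brouwer's theorem gives (iii). ∎

## 3. Hamiltonian formalism

We write $\nabla=\partial_{\bar u}$. Equation (NLS) is $i\partial_tu=\nabla H(u)$, where
$$H=H_2+P,\qquad H_2=\sum(\lambda_j+m_j)|u_j|^2,\qquad P=\frac\varsigma{p+1}\int|u|^{2p+2}.$$
All our polynomials are real valued and invariant under $u\mapsto e^{i\alpha}u$. The *charge* of a monomial $u_{j_1}\cdots u_{j_q}\bar u_{j_{q+1}}\cdots\bar u_{j_{2q}}$ is $\kappa=\sum_{i\le q}(e_{j_i}-e_{j_{q+i}})$. The Poisson bracket with $H_2$ multiplies this monomial by $\pm i(2\mathfrak m(\kappa)+\kappa\cdot m)$.

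**Definition 3.1.** The class $\mathscr H_d$ consists of the homogeneous polynomials of degree $d$ whose gradient is a continuous polynomial map from $\widehat H^\sigma$ to itself for every $\sigma\ge1$. The class $\mathscr Z^\nu$ consists of the homogeneous polynomials of degree at least $4$ whose monomials have zero momentum and coefficients $O(\mathfrak p(\mathbf j)^\nu)$.

By (1.1), $P\in\mathscr H_{2p+2}$. The Poisson bracket corresponds to the commutator of vector fields, so $\{\mathscr H_d,\mathscr H_{d'}\}\subset\mathscr H_{d+d'-2}$. The coefficients of any $Q\in\mathscr H_d$ satisfy
$$|Q_{\mathbf j}|\lesssim\mathfrak p(\mathbf j)^{1/2}.\tag{3.1}$$
To see this, evaluate the multilinear map of $\nabla Q$ on Hermite functions, with $\sigma=1$ and with the largest index as output.

We denote by $[Q]$ the sum of the monomials of $Q$ with $\mathfrak m(\kappa)=\kappa_0=\kappa_1=\kappa_2=0$. It is an average of $Q$ over a torus acting unitarily on each $\widehat H^\sigma$, so $[Q]\in\mathscr H_d$.

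**Lemma 3.2.** *Assume Lemma 2.3(i). For every $Q\in\mathscr H_d$ there is $\chi\in\mathscr H_d$ with $\{H_2,\chi\}+Q=[Q]$.*

*Proof.* We must divide the coefficients of $Q-[Q]$ by $2\mathfrak m(\kappa)+\kappa\cdot m$. Fix $N\ge2$. By averaging over the phases of $u_0,\dots,u_N$, we split $Q-[Q]$ into finitely many (complex valued) pieces, on each of which $\kappa'=(\kappa_0,\dots,\kappa_N,0,\dots)$ is constant. We measure each piece by the norm of the multilinear map of its gradient on $\widehat H^\sigma$.

Consider the sequence $a\mapsto(2a+\kappa'\cdot m)^{-1}$, with $a=0$ omitted if $\kappa_0=\kappa_1=\kappa_2=0$. By Lemma 2.3(i), its $\ell^2$ norm is at most a constant $C_d$ independent of $N$. Division by $2\mathfrak m(\kappa)+\kappa'\cdot m$ is therefore an average along the periodic flow $e^{itT}$ against an $L^2$ function, and it has norm at most $C_d$.

Multiplication by $(\kappa-\kappa')\cdot m$ is the commutator with a diagonal operator, and it has norm at most $d\sup_{j>N}|m_j|$. For $N$ large, a Neumann series completes the division. ∎

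**Lemma 3.3.** *We have $\{\mathscr Z^\nu,\mathscr Z^{\nu'}\}\subset\mathscr Z^{\nu+\nu'}$. If $Q\in\mathscr Z^\nu$ and $\sigma>2\nu+1$, then $\nabla Q$ is a continuous polynomial map on $\widehat H^\sigma$.*

*Proof.* In a monomial of zero momentum, each index is determined by the others and is $O$ of their maximum. A coefficient of the bracket is thus a sum of boundedly many products $Q_{\mathbf j,i}Q'_{\mathbf j',i}$. Since $i\lesssim\max\mathbf j'$, we have $\mathfrak p(\mathbf j,i)\lesssim\mathfrak p(\mathbf j,\mathbf j')$. The same holds for $\mathfrak p(\mathbf j',i)$, which proves the first claim.

If $j_1$ is the largest index of $\mathbf j$, then
$$\lambda_i^{\sigma/2}\,\mathfrak p(\mathbf j,i)^\nu\lesssim\lambda_{j_1}^{\sigma/2}\prod_{a\ge2}\lambda_{j_a}^\nu.$$
The second claim follows from Young's convolution inequality and $\sum\lambda_j^\nu|u_j|\lesssim\|u\|_\sigma$. ∎

## 4. Birkhoff normal form theorems

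From now on, $M$ satisfies Lemma 2.3.

**Theorem 4.1.** *Let $r\ge1$. There is a symplectic map $\tau$, commuting with $u\mapsto e^{i\alpha}u$, such that*
$$H\circ\tau=H_2+Z_1+\dots+Z_r+\mathcal R,\qquad Z_q=[Z_q]\in\mathscr H_{2pq+2},\qquad Z_1=[P].$$
*For every $\sigma\ge1$, the maps $\tau^{\pm1}$ are real analytic near $0$ in $\widehat H^\sigma$, and there*
$$\|\tau^{\pm1}(u)-u\|_\sigma\lesssim\|u\|_\sigma^{2p+1},\qquad\|\nabla\mathcal R(u)\|_\sigma\lesssim\|u\|_\sigma^{2p(r+1)+1}.$$

*Proof.* For $q=1,\dots,r$, we apply Lemma 3.2 to the term of degree $2pq+2$ and compose with the time-one flow of $\chi$. This flow is analytic near $0$ in every $\widehat H^\sigma$. Since $\{H_2,\chi\}\in\mathscr H_{2pq+2}$, all the terms of the Lie expansion other than $H_2$ belong to classes $\mathscr H_{2pq'+2}$. Taylor's formula gives the estimates. ∎

For $\sigma\ge3$, solutions in $\widehat H^\sigma$ are $C^1$ in time with values in $\widehat H^{\sigma-2}$. So the chain rule applies, and $\tau^{-1}$ maps small solutions of (NLS) to solutions of the equation with Hamiltonian $H\circ\tau$.

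**Proof of Theorem 1.2.** Let $\nu=48k$. By (3.1), $Z_q\in\mathscr Z^{(2q-1)\nu}$. A nonzero charge with zero momentum has at least three points in its support. By Lemma 2.3(ii), its divisor is $\gtrsim\mathfrak p(\mathbf j)^{-\nu}$.

For $q=1,\dots,r$, we remove the monomials of degree $2pq+2$ with $\kappa\ne0$ by a generator in $\mathscr Z^{2q\nu}$. By Lemma 3.3, the term of degree $2pq'+2$ stays in $\mathscr Z^{(2q'-1)\nu}$ at each step. Since $s-2>4r\nu+1$, the vector fields of the generators and of the terms with $q'\le r$ are continuous on $\widehat H^s$ and on $\widehat H^{s-2}$.

The full change of variables is $u\mapsto u+O(\|u\|_s^{2p+1})$. The new Hamiltonian is a function of the actions, plus a remainder whose gradient is $O(\|u\|_s^{2p(r+1)+1})$ in $\widehat H^s$. In the new variables, as long as $\|u\|_s\le3\varepsilon$,
$$\sum_j\lambda_j^s\big|\partial_t|u_j|^2\big|\lesssim\varepsilon^{2p(r+1)+2}.$$
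Integration in time and a continuity argument conclude the proof. ∎

We now prepare the proof of Theorem 1.1. Fix an even $d$, and take $L$, $S$ and $\mathcal B$ from Proposition 2.4. Write $I=(|u_j|^2)_{j\le2}$ and $w=(u_j)_{j\ge3}$. The truncated normal form depends only on $I$ and $w$:
$$H_2+Z_1+\dots+Z_r=\mathcal Z(I;w)=\mathcal Z_0(I)+\sum_j\Omega_j(I)|w_j|^2+\mathcal Z_4(I;w)+\cdots$$
The quadratic part is diagonal because the momentum vanishes.

Let $I=\rho\iota$ with $\iota\in\mathcal B$. Expanding $[P]$, and using (3.1) for the terms with $q\ge2$, we get two facts.

- $\Omega_j=\lambda_j+\Omega_j^0(\iota)+O(\rho^{2p})$, uniformly in $j$.
- The coefficients of $\mathcal Z_4$ with indices in $S$ are those of the zero momentum part of $\varsigma\mathsf c\rho^{p-1}\int W_{p-1}(\iota)|w|^4$, up to $O(\rho^{2p-1}L)$.

We split $w=z+v$, where $z=(w_j)_{j\in S}$. Below, $L^{O(1)}$ denotes a power of $L$ whose exponent may depend on $p,k,d$, **but not on $r$ or $s$**.

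**Proposition 4.2.** *For $I\in\rho\mathcal B$ there is a symplectic map $\tau_I$, defined for $\|w\|_1\le L^{-O(1)}$, with the following properties. It acts only on the modes $j\le3dL$, it commutes with $e^{i\alpha}$ and $e^{itT}$, and $\|\tau_I^{\pm1}(w)-w\|_4\le L^{O(1)}\|w\|_0^3$. Moreover,*
$$\mathcal Z(I;\tau_I(w))=\mathcal K(z)+\mathcal K_2(z,v)+\mathcal K_3(z,v)+\mathcal R'(w),$$
*where*

- *$\mathcal K$ is a polynomial with real coefficients and charges in $\mathbb Z\mathbf b$, whose terms of degree at most $4$ are the corresponding terms of $\mathcal Z$;*
- *$\mathcal K_2$ is a Hermitian form in $v$, and $\mathcal K_3$ is at least cubic in $v$;*
- *the terms of degree at least $4$ of these polynomials have gradients of norm at most $L^{O(1)}$ on $\widehat H^1$;*
- *$\|\nabla\mathcal R'(w)\|_1\le L^{O(1)}\|w\|_1^{d+1}$.*

*All these objects depend continuously on $I$.*

*Proof.* In degrees $4,6,\dots,d$ successively, we remove three kinds of monomials:

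- those with no factor $v,\bar v$ and with $\kappa\notin\mathbb Z\mathbf b$;
- those with exactly one such factor;
- those with exactly two, of type $vv$ or $\bar v\bar v$.

They have zero momentum, so all their indices are at most $3dL$. Since $\mathfrak m(\mathbf a)=2$ and $\mathfrak m(\mathbf b)=0$, their charges are not in $\operatorname{span}(\mathbf a,\mathbf b)$. By Proposition 2.4(ii), their divisors satisfy $|\kappa\cdot\Omega|\ge\frac12L^{-k-6}$.

Each generator is therefore a sum of $L^{O(1)}$ monomials of zero momentum, with coefficients at most $L^{O(1)}$. The estimates follow from Taylor's formula on a ball of radius $L^{-O(1)}$. Here and in Theorem 4.1, the generators have purely imaginary coefficients, so the Hamiltonians keep real coefficients. ∎

## 5. Proof of the main result

Let $B\ge2$ be an integer. It will be fixed at the very end as an absolute constant. Set
$$d=40B,\qquad\Lambda=L^s,\qquad\eta=\Lambda^{-3B},\qquad t_*=\Lambda^3/\eta,\qquad r=\lceil ds\rceil.$$
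We take $s_*\ge3d+4$ so large that each of the finitely many powers $L^{O(1)}$ below is at most $\Lambda^{1/10}$ for $s\ge s_*$. Then we fix $s$ and let $L\to\infty$.

We write $X\preceq Y$, or $X=O_\preceq(Y)$, when $|X|\lesssim\Lambda^CY$ with an **absolute** exponent $C$. In particular $C$ does not depend on $B$.

### 5.1 The initial datum

Let $\mathbf 1$ be the indicator vector of $\operatorname{supp}\mathbf b$. Up to terms of degree at least $6$ in these four modes, $\mathcal K$ is a function of the actions plus
$$\varsigma J'\operatorname{Re}(z_{l+2}z_{l'}\bar z_l\bar z_{l'+2}),$$
where $J'$ depends on $|z_n|^2$ and $|z_{n+2}|^2$. Let $\Omega'$ and $2\varsigma A'$ be the gradient and the Hessian of that function of the actions.

We evaluate $\Omega',A',J'$ at the point where $|z_n|=|z_{n+2}|=\Lambda^{-1}$ and the other four modes vanish. Then
$$\Omega'=\lambda+\Omega^0+O(\rho^{2p}),\qquad(A',J')=\rho^{p-1}\big((A,J)+O(\rho^pL)\big).$$
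In particular, $J'$ and $\mathbf a\cdot A'\mathbf b$ lie between $L^{-O(1)}$ and $o(1)$. Define
$$\mu_0=\frac{\varsigma}{2J'\Lambda^3},\qquad\delta_1=2\eta\,(\mathbf a\cdot A'\mathbf b)\sqrt{\tfrac14-\mu_0^2},\qquad\delta_0=\frac{\delta_1\sin1}{1-L^{-3}}.$$
By Proposition 2.4(iii), we can fix $I\in\rho\mathcal B$ such that
$$\mathbf a\cdot(\Omega'+\varsigma\eta A'\mathbf 1)=4-\varsigma\delta_0,\qquad\mathbf b\cdot(\Omega'+\varsigma\eta A'\mathbf 1)=0,\qquad J'+\mathbf b\cdot A'\mathbf b=0.\tag{5.1}$$
Set
$$\delta(t)=\delta_0-\delta_1\sin(t/t_*),\qquad\Theta(t)=4t-\varsigma\int_0^t\delta.$$
On $[0,t_*]$, the function $\delta$ decreases from $\delta_0$ to $\delta_0L^{-3}$.

For $\psi\in\mathbb T$ and $\varphi\in\mathbb T^3$, let $w_\psi=\tau_I\big(\Lambda^{-1}(h_n+e^{-i\psi}h_{n+2})\big)$ and
$$\mathcal F(\varphi,\psi)=(p+1)\int\Big|\tau\Big(\sum_{j\le2}\sqrt{I_j}\,e^{-i\varphi_j}h_j+w_\psi\Big)\Big|^{2p}dx,\qquad G(\psi)=\int_{\mathbb T^3}\mathcal F\,\frac{d\varphi}{(2\pi)^3}.$$

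**Lemma 5.1.** *We have $G\asymp\rho^p$, $|G^{(i)}|\lesssim L^i$, and $\max G-\min G\ge\Lambda^{-2}L^{-O(1)}$.*

*Proof.* The mean over $\varphi$ is an analytic function of $w$, invariant under $w\mapsto e^{i\alpha}w$. Its value at $w=0$ is $\asymp\rho^p$. Its quadratic part is
$$(p+1)p^2\int W_{p-1}(I)|w|^2+O(\rho^{2p-1}\|w\|_1^2).$$
Since $p\ge2$, the function $W_{p-1}$ is Schwartz, and (2.1) gives $-\int W_{p-1}(I)h_nh_{n+2}\asymp\rho^{p-1}K^{-1/2}$. Hence $G(\pi)-G(0)\asymp\Lambda^{-2}\rho^{p-1}K^{-1/2}$.

The bound on the derivatives follows from $w_\psi=e^{-i\psi(T-\lambda_n)/4}w_0$. ∎

Define $g\ge0$ and $R>0$ by
$$G=(1+g)\min G,\qquad\delta_0=\frac{2\min G}{\pi R^3}.\tag{5.2}$$
Then $\Lambda^{B-1}\le R\le\Lambda^{B+1}$, $\ \eta+\delta_0\preceq R^{-3}$ and $t_*\preceq R^3$.

We use polar coordinates $(x,\xi)=\sqrt\lambda\,(\sin\theta,\cos\theta)$ in the phase plane. Let $\psi_0$ be a zero of $g$. Let $\phi$ be the normalized Gaussian coherent state centered at $\lambda=R^2$, $\theta=-\psi_0/2$. It satisfies $\|\phi\|_\sigma\lesssim R^\sigma$.

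Write $z_j=|z_j|e^{-i\vartheta_j}$. Choose $z^0$ with $z^0_n=z^0_{n+2}=\Lambda^{-1}$, with $|z_j^0|^2=\eta/2$ on $\operatorname{supp}\mathbf b$, and with $\mathbf b\cdot\vartheta=2\arccos(2\mu_0)$. Our initial datum is
$$u(0)=\tau\Big(\sum_{j\le2}\sqrt{I_j}\,h_j+\tau_I(z^0)\Big)+L^{-k}R^{-s}\phi.\tag{5.3}$$
Since $\|\tau_I(z^0)\|_{s+1}\lesssim\Lambda^{-1}L^{(s+1)/2}$, the first term is $O(\rho^{1/2})$ in $\widehat H^{s+1}$. In particular,
$$\|u(0)\|_s\le C_s\rho^{1/2}.\tag{5.4}$$

We argue by contradiction and **assume that**
$$\|u(t)\|_s\le L^k\qquad\text{for all }t\in[0,t_*].\tag{5.5}$$
Interpolating with $\|u(t)\|_1\lesssim\rho^{1/2}$ gives $\|u(t)\|_4\le\rho^{1/4}$, provided $s_*$ is large enough.

### 5.2 The potential created by the solution

**Proposition 5.2.** *For every integer $N\ge1$ and every $0\le t\le t_*-N\pi/2$,*
$$\frac{p+1}N\sum_{i=0}^{N-1}\int|u(t+i\pi/2)|^{2p}dx=G(\Theta(t))+O_\preceq(N^{-1}+N\eta^{1/2}).$$

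*Proof.* **Step 1: reduction to $\mathcal K$.** By the choice of $r$, $\|\nabla\mathcal R(\tau^{-1}u)\|_4\le\Lambda^{-3d}$. The second term of (5.3) is also $O(\Lambda^{-3d})$ in $\widehat H^4$. So the three low actions of $\tau^{-1}u$ stay within $\Lambda^{-2d}$ of $I$.

Write the remaining modes of $\tau^{-1}u$ as $\tau_I(z+v)$. Suppose that, on some interval starting at $0$,
$$\|z\|_0\le2\Lambda^{-1},\qquad\|v\|_0\le\Lambda^{-d/2}.\tag{5.6}$$
On this interval, $z+v$ solves the equation of $\mathcal K+\mathcal K_2+\mathcal K_3$ up to an error at most $\Lambda^{-d}$ in $\widehat H^1$. Also $\|v\|_4\le1$, so $\|v\|_1\le\|v\|_0^{3/4}$. The Hamiltonian $\mathcal K+\mathcal K_2$ conserves $\|v\|_0^2$. Therefore
$$\big|\partial_t\|v\|_0^2\big|\le L^{O(1)}\|v\|_0^{9/4}+2\Lambda^{-d}\|v\|_0\le L^{O(1)}\Lambda^{-d-5B}=o(\Lambda^{-d}/t_*).$$

Moreover, $z$ solves the equation of $\mathcal K$ up to an error $L^{O(1)}\|v\|_1^2+\Lambda^{-d}\le\eta^9$. Under the flow of $\mathcal K$, the vector of actions moves only in the direction $\mathbf b$. Hence there is a function $y(t)$ such that, up to $O(\eta^3)$,
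$$|z_n|^2=|z_{n+2}|^2=\Lambda^{-2},\qquad|z_j|^2=\eta\big(\tfrac12+y\,\mathbf b_j\big)\quad(j\in\operatorname{supp}\mathbf b).$$
These estimates improve (5.6). By continuity, they hold on all of $[0,t_*]$.

**Step 2: the drift.** Let $\gamma=\mathbf b\cdot\vartheta$. As long as $|y|\le0.45$ and $|\gamma-\pi|\le1$, Hamilton's equations and (5.1) give, up to errors $L^{O(1)}\eta^2$,
$$\dot y=\varsigma J'\eta\,(\tfrac14-y^2)\sin\gamma,\qquad\dot\gamma=-2\varsigma J'\eta\,y\,(1+\cos\gamma),$$
$$\mathbf a\cdot\dot\vartheta=4-\varsigma\delta_0+2\varsigma\eta\,(\mathbf a\cdot A'\mathbf b)\,y.$$
Without the errors, the first two equations conserve $\mu=\sqrt{1/4-y^2}\,\cos(\gamma/2)$. Thus $|\mu-\mu_0|\le\Lambda^4\eta$.

The right side of the first equation equals $2\varsigma J'\eta\,\mu\sqrt{1/4-y^2-\mu^2}$. By the choice of $\mu_0$,
$$\dot y=t_*^{-1}\sqrt{\tfrac14-\mu_0^2-y^2}+O_\preceq(\eta^2).$$
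The main term has Lipschitz constant $O(1/t_*)$ in $y$. Gronwall's lemma gives
$$y=\sqrt{\tfrac14-\mu_0^2}\,\sin(t/t_*)+O_\preceq(\eta).$$
For $B$ large this keeps $|y|<0.43$ and $\gamma=\pi+o(1)$, so it holds up to time $t_*$. Integrating the third equation, we obtain $\mathbf a\cdot\vartheta=\Theta(t)+O_\preceq(\eta)$.

**Step 3: averaging.** For $j\le2$, let $-\vartheta_j$ be the argument of the $j$-th mode of $\tau^{-1}u$, and set $\varphi_j=\vartheta_j-\vartheta_n$. Neglecting $v$ and the four modes of size $\eta^{1/2}$, we get
$$(p+1)\int|u(t)|^{2p}=\mathcal F(\varphi(t),\Theta(t))+O_\preceq(\eta^{1/2}),\qquad\dot\varphi_j=\varpi_j+O_\preceq(\eta^{1/2}),$$
where
$$\varpi_j=(\partial_{I_j}\mathcal Z)(I;w_\psi)-\Omega_n'=2(j-n)+m_j+o(1).$$
The number $\varpi_j$ does not depend on $\psi$, because $\mathcal Z(I;\cdot)$ is invariant under $e^{i\alpha}$ and $e^{itT}$.

Truncate the Taylor series of $\tau$ at a high order independent of $L$. This shows that, up to $O(\eta)$, $\mathcal F$ is a trigonometric polynomial in $\varphi$ of bounded degree with bounded coefficients. By Lemma 2.3(i), each of its nonzero frequencies $\kappa\in\mathbb Z^3$ satisfies $|e^{i\pi\kappa\cdot\varpi/2}-1|\gtrsim1$.

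Finally, $\Theta(t+i\pi/2)=\Theta(t)+O(N\delta_0)$ modulo $2\pi$. Summing geometric series completes the proof. ∎

### 5.3 A moving trap

Let $\mathsf t=\delta_0t\in[0,\delta_0t_*]\subset[0,\Lambda^3]$ be the slow time. In this subsection a dot denotes $\partial_{\mathsf t}$. The function $X_*=(\delta/\delta_0)^{-2/3}$ increases from $1$ to $L^2$, and
$$0\le\dot X_*\le L^{O(1)}\Lambda^{-3},\qquad|\ddot X_*|\le L^{O(1)}\Lambda^{-6}.$$
We shall see that, in the variables $X=\lambda/R^2$ and $\psi=\Theta(t)-2\theta$, the high frequencies are transported by the vector field
$$\mathcal V=\partial_{\mathsf t}+2\varsigma g'(\psi)X^{-1/2}\partial_X+\varsigma\big((1+g(\psi))X^{-3/2}-X_*^{-3/2}\big)\partial_\psi.$$

**Lemma 5.3.** *There is a smooth function $\mathsf b(\mathsf t,X,\psi)\in[0,1]$, $2\pi$-periodic in $\psi$ and supported in $X_*/2\le X\le2X_*$, such that $\mathsf b(0,1,\psi_0)=1$ and $\mathcal V\mathsf b\ge0$. Each of its derivatives is $\preceq1$.*

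*Proof.* Cut the circle at a maximum point of $g$, so that $\psi$ ranges over an interval contained in $[-2\pi,2\pi]$. On the rectangle formed by this interval and $X_*/2\le X\le2X_*$, let
$$E=X_*^{-3/2}X+2(1+g)X^{-1/2}-3X_*^{-1/2}\ \asymp\ X_*^{-5/2}(X-X_*)^2+gX_*^{-1/2}.$$
Direct computation gives
$$\mathcal VE=-\tfrac32X_*^{-5/2}(X-X_*)\dot X_*,\qquad\varsigma\mathcal V\psi=-\tfrac32X_*^{-5/2}(X-X_*)+O(E/X_*).$$
So $\tilde E=E-\varsigma\dot X_*\psi$ satisfies, with an absolute constant $C$,
$$|\mathcal V\tilde E|\le CE\,\dot X_*/X_*+C|\ddot X_*|.$$

Let $\mathsf h=\Lambda^{-5/2}X_*^{3C}(1+\mathsf t\Lambda^{-3})$. Then $|E-\tilde E|\le\mathsf h/2$. Where $\mathsf h\le\tilde E\le2\mathsf h$, we get
$$\mathcal V\tilde E\le3C\mathsf h\,\dot X_*/X_*+\Lambda^{-11/2}\le\dot{\mathsf h},\qquad\text{hence}\qquad\mathcal V(\tilde E/\mathsf h)\le0.$$
Set $\mathsf b=\chi_0(\tilde E/\mathsf h)$, where $\chi_0$ is smooth, nonincreasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

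By Lemma 5.1, on the boundary of the rectangle we have $E\ge\Lambda^{-2}L^{-O(1)}>3\mathsf h$. So $\mathsf b$ vanishes near this boundary and extends smoothly by zero. ∎

### 5.4 The equation of the high frequencies

Let $U=\Pi_{<L^{20B}}u$. By (5.5), $\|u-U\|_1\le R^{-5}$. Set
$$V=\varsigma(p+1)|U|^{2p},\qquad\tilde V=\varsigma p|U|^{2p-2}U^2,\qquad f=L^kR^s\,\Pi_{\ge R^2/16}u.$$
The equation bounds $\partial_tu$ and $\partial_t^2u$ in $L^2$. Hence each fixed Schwartz seminorm of $V$, of $\tilde V$ and of their first two time derivatives is at most $L^{O(1)}$.

By (5.5), $\|f\|_0\preceq1$. The first term of (5.3) is bounded in $\widehat H^{s+1}$, so $\|f(0)-\phi\|_0=o(1)$.

**Lemma 5.4.** *On $[0,t_*]$ we have*
$$i\partial_tf=(T+V)f+\tilde V\bar f+e,\qquad\|e\|_0\preceq1,\qquad\|\Pi_{\ge R^2/4}\,e\|_0\preceq R^{-5}.\tag{5.7}$$
*Moreover, there is an absolute $N_0$ such that, on every time interval of length at most $\pi$,*
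$$\int\|\langle x\rangle^{-N_0}f\|_0\,dt\preceq R^{-1/2}.\tag{5.8}$$

*Proof.* The term $Mf$ is $O_\preceq(R^{-2k})$. Write
$$\varsigma|u|^{2p}u=\tfrac1{p+1}VU+V(u-U)+\tilde V\,\overline{(u-U)}+Q.$$
Each term of $Q$ has at least two factors $u-U$ or $\overline{u-U}$. By (1.1), $\|Q\|_s\lesssim\|u\|_s\|u-U\|_1$. So $Q$ contributes $O_\preceq(R^{-5})$ to $e$.

The $q$-fold commutator of $T$ with $V$ is a differential operator of order $q$, with coefficients $O_q(L^{20B(q+1)})$. Therefore
$$|\langle Vh_i,h_j\rangle|\lesssim_qL^{20B(q+1)}\lambda_i^{q/2}|\lambda_j-\lambda_i|^{-q}.$$
Since $L^{20B}\le R^{1/2}$, it follows that $\|\Pi_{\ge2a}V\Pi_{<a}\|=O(R^{-\infty})$ for $a\asymp R^2$. The same holds for $\tilde V$.

Up to $O_\preceq(R^{-5})$, we thus have
$$e=L^kR^s\,\Pi_{\ge R^2/16}(Vu+\tilde V\bar u)-Vf-\tilde V\bar f.$$
In this formula we may replace $u$ by $\Pi_{\ge R^2/32}u$, which gives $\|e\|_0\preceq1$. After applying $\Pi_{\ge R^2/4}$, we may replace $u$ by $\Pi_{\ge R^2/16}u$, and then the terms cancel. This proves (5.7).

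If $f_0=\Pi_{\ge R^2/16}f_0$, then Parseval's identity in time and (2.1) give
$$\int_0^\pi\|\langle x\rangle^{-N_0}e^{-itT}f_0\|_0^2\,dt=\pi\sum_j|(f_0)_j|^2\,\|\langle x\rangle^{-N_0}h_j\|_0^2\lesssim R^{-1}\|f_0\|_0^2.$$
The function $(i\partial_t-T)f$ has the same spectral support and has norm $\preceq1$. Duhamel's formula gives (5.8). ∎

### 5.5 Transport

Let $\operatorname{Op}$ be the Weyl quantization, and set
$$b(t,x,\xi)=\mathsf b\big(\delta_0t,\ \lambda/R^2,\ \Theta(t)-2\theta\big),\qquad\mathcal D=\partial_t+2\xi\partial_x-2x\partial_\xi=\partial_t+2\partial_\theta.$$
Then $\partial^\alpha_{x,\xi}b\preceq R^{-|\alpha|}$, and
$$\mathcal Db=\delta_0\big(\partial_{\mathsf t}-\varsigma X_*^{-3/2}\partial_\psi\big)\mathsf b.\tag{5.9}$$
Let $N=\lfloor R^{1/4}\rfloor$ and $t_1=t_*-N\pi$.

**Proposition 5.5.** *We have*
$$\langle\operatorname{Op}(b)f,f\rangle(t_1)\ge\langle\operatorname{Op}(b)f,f\rangle(0)-O_\preceq(R^{-1/16}).$$

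*Proof.* We use the facts (W1)–(W5) of the Appendix. They involve only an absolute number of derivatives. All the symbols that we construct are supported in $R^2/2\le\lambda\le2R^2L^2$.

We say that a symbol $a$ is *localized of order $-j$* if $\partial_x^\alpha\partial_\xi^\beta a\preceq R^{-j-\beta}\langle x\rangle^{-q}$ for all the $\alpha,\beta,q$ that we need. We call an operator $\mathsf E$ *negligible* if $\|\mathsf E\langle x\rangle^{N_0}\|\preceq R^{-3}$. Localized symbols of order $-3$ give negligible operators.

We call a function of time *negligible* if its $L^1$ norm on each unit interval is $\preceq R^{-3-1/16}$. By (5.8), negligible operators give negligible quadratic expressions in $f,\bar f$. Since $t_*\preceq R^3$, it suffices to correct $\langle\operatorname{Op}(b)f,f\rangle$ by terms $O_\preceq(R^{-2})$ so that its derivative is bounded below by a negligible function.

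**Step 1: the first corrector.** Let $\chi_1$ be a cutoff equal to $1$ on $[-\frac14,\frac14]$ and supported in $[-\frac12,\frac12]$. Set
$$\tilde b=\chi_1(x/R)\,\frac{\partial_\xi b}{2\xi},\qquad b_1=V\tilde b,\qquad\mathsf r=(\partial_tV)\,\tilde b+V\,\mathcal D\tilde b.$$
On the support of $\tilde b$ we have $|\xi|\ge R/2$. So $b_1$ and $\mathsf r$ are localized of order $-2$, and
$$\mathcal Db_1=\chi_1(x/R)\,\partial_xV\,\partial_\xi b+\mathsf r.$$
By (W3), modulo negligible operators,
$$\operatorname{Op}(\mathcal Db_1)+i[V,\operatorname{Op}(b+b_1)]=\operatorname{Op}(\mathsf r).\tag{5.10}$$

**Step 2: the second corrector.** Let $\Phi_\sigma$ be the rotation $\theta\mapsto\theta+2\sigma$, and let $\ell=N\pi/2$. Define
$$b_2(t)=\int_0^\ell\Big(1-\frac\sigma\ell\Big)\,\mathsf r(t+\sigma)\circ\Phi_\sigma\,d\sigma,\qquad\bar{\mathsf r}(t)=\frac1\ell\int_0^\ell\mathsf r(t+\sigma)\circ\Phi_\sigma\,d\sigma.$$
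An integration by parts gives $\mathcal Db_2=\bar{\mathsf r}-\mathsf r$.

On a circle of radius $\gtrsim R$, the mean of $\langle x\rangle^{-2}$ is $O(1/R)$. Hence $\partial^\alpha b_2\preceq NR^{-3}$ and $\partial^\alpha\bar{\mathsf r}\preceq R^{-3}$. By (W1) and (5.8), the pairings of $\operatorname{Op}(b_2)f$ with $Vf$ and with $\tilde V\bar f$ are negligible. By (W5) and (5.7), all terms containing $e$ are negligible, here and in Step 3.

Using (W2) and (5.10), we obtain, up to negligible functions,
$$\frac d{dt}\langle\operatorname{Op}(b+b_1+b_2)f,f\rangle=\langle\operatorname{Op}(\mathcal Db+\bar{\mathsf r})f,f\rangle+\operatorname{Re}\int f\cdot2i\,\overline{\tilde V}\operatorname{Op}(b+b_1)f\,dx.\tag{5.11}$$

**Step 3: the conjugate term.** For $\mathsf A=\operatorname{Op}(a)$, equation (5.7) gives, apart from the terms containing $e$,
$$\frac d{dt}\operatorname{Re}\int f\,\mathsf Af=\operatorname{Re}\int f\big(\partial_t\mathsf A-i(T+V)\mathsf A-i\mathsf A(T+V)\big)f+\operatorname{Im}\langle\tilde V\mathsf Af,f\rangle+\operatorname{Im}\langle\mathsf A\tilde V\bar f,\bar f\rangle.$$

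By (W3), $\overline{\tilde V}\operatorname{Op}(b+b_1)=\operatorname{Op}(c)$ modulo a negligible operator, where $c-\overline{\tilde V}b$ is localized of order $-1$. Choose
$$a=\frac c\lambda+\frac1{2i\lambda}\Big(\partial_t+\frac i2\Delta_{x,\xi}-2iV\Big)\frac{\overline{\tilde V}b}{\lambda}.$$
This symbol is localized of order $-2$. By (W2) and (W3), the first term on the right above cancels the last term of (5.11), up to a negligible function.

Modulo negligible operators, both $\tilde V\mathsf A$ and $\mathsf A\tilde V$ equal $\operatorname{Op}(|\tilde V|^2b/\lambda)$, which is self-adjoint. So the two imaginary parts are negligible as well.

**Step 4: the averaged symbol.** For $|x|\le R/4$ we have $\tilde b=\partial_\lambda b-\frac{\tan\theta}{2\lambda}\partial_\theta b$. The operator $\mathcal D$ commutes with $\partial_\lambda$ and $\partial_\theta$. So (5.9) and the decay of $V$ give
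$$\mathsf r=(\partial_tV)\,\partial_\lambda b-V\lambda^{-1}\partial_\theta b+O_\preceq(R^{-3}\langle x\rangle^{-2}).$$
Along the path which defines $\bar{\mathsf r}$, the factors $\partial_\lambda b$ and $\lambda^{-1}\partial_\theta b$ are constant up to $O_\preceq(NR^{-5})$.

This path crosses $x=0$ with speed $2\sqrt\lambda$, at the times $t'+i\pi/2$. Here $t'\in[t,t+\pi/2)$ is congruent to $t-\theta/2$ modulo $\pi/2$. Let
$$F=\varsigma\int V\,dx,\qquad F_N(t)=\frac1N\sum_{i<N}F(t+i\pi/2).$$
The integral of $V$ along the path near one crossing is $\varsigma F(t'+i\pi/2)/(2\sqrt\lambda)+O_\preceq(R^{-2})$. The same holds for $\partial_tV$, with $F'$ in place of $F$. The two ends of the path contribute $O_\preceq(R^{-1})$ to these integrals. Thus
$$\bar{\mathsf r}=\frac\varsigma{\pi\sqrt\lambda}\Big(F_N'(t')\,\partial_\lambda b-F_N(t')\,\lambda^{-1}\partial_\theta b\Big)+O_\preceq(R^{-3}/N).$$

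By Proposition 5.2, $F_N-G\circ\Theta\preceq R^{-1/4}$. The second derivative of this difference is $\preceq1$, so by interpolation its first derivative is $\preceq R^{-1/8}$. Also $\Theta(t')=\Theta(t)-2\theta+O(\delta_0)$ modulo $2\pi$. With $\psi=\Theta(t)-2\theta$, we deduce
$$F_N(t')=G(\psi)+O_\preceq(R^{-1/8}),\qquad F_N'(t')=4G'(\psi)+O_\preceq(R^{-1/8}).$$
Together with (5.2) and (5.9), this yields
$$\mathcal Db+\bar{\mathsf r}=\delta_0\,\mathcal V\mathsf b+\mathsf q,\qquad\mathsf q\preceq R^{-3-1/8}.$$

The derivatives of $\mathsf q$ in $(x,\xi)$ are $\preceq R^{-3}$. By interpolation, those which appear in (W1) are $\preceq R^{-3-1/16}$. So $\langle\operatorname{Op}(\mathsf q)f,f\rangle$ is negligible.

Finally, $\mathcal V\mathsf b\ge0$ by Lemma 5.3, so (W4) gives $\operatorname{Op}(\delta_0\mathcal V\mathsf b)\ge-O_\preceq(R^{-5})$. The three correctors have norm $O_\preceq(R^{-2})$. Integrating over $[0,t_1]$ proves the proposition. ∎

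### 5.6 Proof of Theorem 1.1

The error in Proposition 5.5 is $O(\Lambda^CR^{-1/16})$ with $C$ absolute, and $R\ge\Lambda^{B-1}$. We now fix the absolute constant $B$ so large that this error, and the errors $O_\preceq(\eta)$ in the proof of Proposition 5.2, tend to $0$.

By (W1), $\|\operatorname{Op}(b)\|=O(1)$. At the center of $\phi$ we have $b(0)=1$, and everywhere $\nabla b\preceq R^{-1}$. Hence $\langle\operatorname{Op}(b)f,f\rangle(0)=1+o(1)$, and Proposition 5.5 gives
$$\langle\operatorname{Op}(b)f,f\rangle(t_1)\ge\tfrac12.$$

At time $t_1$ we have $X_*\ge L^2/2$, so $b(t_1)$ is supported in $\lambda\ge R^2L^2/4$. By (W5), $\|\Pi_{\ge R^2L^2/8}f(t_1)\|_0\gtrsim1$. Therefore
$$\|u(t_1)\|_s\gtrsim L^{-k}R^{-s}(RL)^s=L^{s-k}.$$
For $s>2k$ and $L$ large, this contradicts (5.5). So, for all large $L$, the solution with datum (5.3) satisfies
$$\|u(t)\|_s>L^k\qquad\text{for some }t\le t_*=L^{3(B+1)s}.$$

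Given a small $\varepsilon$, let $L$ be the least integer with $C_s\rho^{1/2}\le\varepsilon$. Then $\|u(0)\|_s\le\varepsilon$ by (5.4). Moreover $L\asymp\varepsilon^{-2p/(k-2)}$, so $L^k\ge1/\varepsilon$ and $L\le\varepsilon^{-3p/k}$. The theorem follows with $C_*=9(B+1)$. The exceptional set of multipliers comes from Lemma 2.3 and Proposition 2.4, and it does not depend on $s$. ∎

## A. Appendix

We use the following standard facts on the Weyl quantization; see [22, Chapters 4 and 6].

**(W1)** *Calderón–Vaillancourt theorem.* $\|\operatorname{Op}(a)\|\le C\sum_{|\alpha|\le C}\|\partial^\alpha a\|_{L^\infty}$, with $C$ absolute.

**(W2)** Since the symbol $\lambda=x^2+\xi^2$ is quadratic,
$$i[T,\operatorname{Op}(a)]=\operatorname{Op}(2\xi\partial_xa-2x\partial_\xi a),\qquad T\operatorname{Op}(a)+\operatorname{Op}(a)T=\operatorname{Op}\big(2\lambda a-\tfrac12\Delta_{x,\xi}a\big).$$

**(W3)** Let $V(x)$ have Schwartz seminorms $\preceq1$, and let $\partial_x^\alpha\partial_\xi^\beta a\preceq R^{-\beta}$. Then, modulo a negligible operator,
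$$V\operatorname{Op}(a)=\operatorname{Op}\big(Va+\tfrac i2V'\partial_\xi a-\tfrac18V''\partial_\xi^2a\big).$$
The same holds for $\operatorname{Op}(a)V$, with $-i$ in place of $i$. This is the composition formula with semiclassical parameter $1/R$ and order function $\langle x\rangle^{-N_0}$.

**(W4)** *Sharp Gårding inequality.* If $a\ge0$ and $\partial^\alpha a\preceq R^{-|\alpha|}$, then $\operatorname{Op}(a)\ge-O_\preceq(R^{-2})$.

**(W5)** Let $\partial^\alpha a\preceq1$, and let $a$ be supported in $\lambda\ge2\mu$ with $\mu\ge R^2/4$. Then $\|\operatorname{Op}(a)\Pi_{<\mu}\|\preceq R^{-5}$.

To check (W5), take a cutoff $\chi$ equal to $1$ on $[1.8,\infty)$ and supported in $[1.5,\infty)$. The composition formula gives $\operatorname{Op}(a)=\operatorname{Op}(a)\operatorname{Op}(\chi(\lambda/\mu))+O_\preceq(\mu^{-3})$. For $\lambda_j<\mu$, the operator $(T-\lambda_j)/\mu$ is uniformly elliptic on the support of $\chi(\lambda/\mu)$, with semiclassical parameter $1/\mu$. Hence $\operatorname{Op}(\chi(\lambda/\mu))h_j=O(\mu^{-\infty})$, and it remains to sum over $j$.
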